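\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rmrk}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Space forms of signature $(4,2)$, null planes and infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pseudo-hyperbolic space $\HH^{4,2}$ is the model for pseudo-riemannian manifolds of signature $(4,2)$ and curvature $-1$. We prove that all its quotients have infinite volume. It follows that, in dimension at most 6, a complete manifold of constant non-zero curvature and finite volume is riemannian or lorentzian, up to the sign of the metric. Compact quotients of $\HH^{4,2}$ were recently excluded by Li and Riestenberg. In the finite-volume problem the group need not be Anosov, or even finitely generated. We bound a Poincar\'e series of the group using properness alone, together with the fact that a skew-symmetric matrix of odd size is singular. The same bound holds for $\HH^{2m,2m-2}$, $m\geq2$, when the holonomy is completely reducible.
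\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equation
\begin{equation}\label{quadric}
y_1^2+y_2^2+y_3^2+y_4^2-y_5^2-y_6^2-y_7^2=-1
\end{equation}
defines a hypersurface $\HH^{4,2}\subset\R^7$, diffeomorphic to $\R^4\times S^2$. The quadratic form on the left induces on it a metric of signature $(4,2)$ and constant curvature $-1$, with isometry group $\OO(4,3)$. In the same way, a form of signature $(p,q+1)$ defines a quadric $\HH^{p,q}$ of signature $(p,q)$.

By a {\em quotient} of $\HH^{p,q}$ we mean a manifold $\Gamma\backslash\HH^{p,q}$, where $\Gamma\subset\OO(p,q+1)$ acts freely and properly discontinuously. For $q\ge2$ these are exactly the connected, geodesically complete manifolds of signature $(p,q)$ and curvature $-1$ \cite{Wo2}. The quadric \eqref{quadric} has many quotients; for instance, $\Gamma$ can be a Zariski dense free subgroup of $\SO(4,3)$ \cite{Be}. Can one of them have finite volume?

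We show that none does. The argument connects three things:
\begin{itemize}
\item the volume of the quotient;
\item the growth of a Poincar\'e series of $\Gamma$;
\item the mutual position of the null planes which $\Gamma$ determines at infinity.
\end{itemize}

\subsection{Summary of main results}

\subsubsection{Space forms of finite volume}

\begin{theorem}\label{main}
Every quotient of $\HH^{4,2}$ has infinite volume.
\end{theorem}

No finiteness assumption is made on the group. The other signatures $(p,q)$ with $p,q\geq2$ and $p+q\le6$ admit only very small groups, and we obtain the following (Sect.~\ref{sec:cor}).

\begin{cor}\label{six}
A geodesically complete pseudo-riemannian manifold of dimension at most $6$, with constant non-zero curvature and finite volume, is riemannian or lorentzian, up to the sign of the metric.
\end{cor}

The bound $6$ is optimal, since $\HH^{4,3}$ has compact quotients \cite{Ku}.

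\subsubsection{A Poincar\'e series}
The singular values of an element $g\in\OO(k+1,k)$ are $1$ and $e^{\pm\mu_1(g)},\ldots,e^{\pm\mu_k(g)}$, where $\mu_1\geq\cdots\geq\mu_k\geq0$. If $\Gamma$ acts properly discontinuously on $\HH^{k+1,k-1}$ then $\mu_k\to\infty$ on $\Gamma$, so
\begin{equation}\label{series}
\cP(t):=\sum_{\gamma\in\Gamma,\ \mu_k(\gamma)\leq t}e^{-\omega(\gamma)},\qquad \omega:=\mu_1+\cdots+\mu_k,
\end{equation}
is a finite sum. For $k\geq2$, finite volume forces $\cP$ to grow exponentially (Prop.~\ref{count}). Our main estimate goes in the opposite direction.

\begin{theorem}\label{linear}
Let $k\geq3$ be odd, and let $\Gamma\subset\OO(k+1,k)$ be a completely reducible group acting properly discontinuously on $\HH^{k+1,k-1}$. Then there is a constant $C$ such that
$$\cP(t)\leq C(1+t),\qquad t\geq0.$$
In particular, a quotient of $\HH^{k+1,k-1}$ by such a group has infinite volume.
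\end{theorem}

A group which is not completely reducible preserves a null subspace. Such groups cannot be dismissed by a density theorem: in dimension 3, a lattice of $\SL_2(\R)$ acts on $\HH^{2,1}=\SL_2(\R)$ with finite covolume and preserves null planes. We treat them in Sect.~\ref{sec:null}, for $k=3$ only. For odd $k\geq5$ we leave this case open.

\subsubsection{Null planes}
Two observations lie behind Thm.~\ref{linear}. The first is that a sufficiently regular sequence in $\Gamma$ with bounded steps determines a null $k$-plane, and that two such sequences either stay together or have {\em transverse} planes (Prop.~\ref{rays}). The second is that, for odd $k$, three pairwise transverse null $k$-planes are never orthogonal to a common positive vector (Lemma~\ref{odd}).

Now fix one null $k$-plane, and assign to each limit plane transverse to it the line orthogonal to both. By the two observations this assignment is injective, and it takes values in an affine space of dimension only $k$. We use it to construct disjoint ellipsoids in a bounded part of that space, whose volumes are controlled by the terms of \eqref{series}.

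\subsection{Background}
The study of the quotients of $\HH^{p,q}$ goes back to Calabi and Markus \cite{CM}, Wolf \cite{Wo1} and Kulkarni \cite{Ku}. The problem of deciding which reductive homogeneous spaces have compact quotients, and which have quotients of finite volume, is discussed by Kobayashi \cite{Ko2} and by Constantine \cite{Co}, who expects the two answers to agree. Less is known about finite volume. See Oh and Witte \cite[Sect.~6]{OW} for homogeneous spaces of $\SO(2,n)$, and Tholozan \cite{Th} for $\HH^{2,1}$.

The compact problem has advanced considerably. Kassel and Tholozan \cite{KT} showed that cocompact groups are sharp, which for $\HH^{4,2}$ means that they are Anosov subgroups. Kassel, Morita and Tholozan found a homotopy obstruction which leaves $\HH^{4,2}$ untouched, and asked about this space \cite[Question~1.15]{KMT}. Li and Riestenberg \cite{LR} then proved that $\HH^{4,2}$ has no compact quotient, by applying Stokes' theorem on a closed 4-manifold associated with the group; see also \cite{Li}. This is the result closest to ours, and Thm.~\ref{main} contains it. For a quotient of finite volume neither the Anosov property nor a closed manifold is available, and we do not use these works.

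Several of our tools have precedents. The properness criterion of Sect.~\ref{sec:sing} is a special case of that of Benoist \cite{Be} and Kobayashi \cite{Ko1}. The proof of Prop.~\ref{rays} develops Kassel's idea \cite{Ka} of following a sequence with bounded steps until it must return close to the isotropy group. Lemma~\ref{alphabet} is a form of a lemma of Abels, Margulis and Soifer \cite{AMS}. Ellipsoids on limit sets are used to estimate critical exponents of Anosov groups by Pozzetti, Sambarino and Wienhard \cite{PSW}. Lemma~\ref{twisted} rests on the familiar link between non-amenability and the Laplacian, as in \cite{Br}.

\section{Volume and the Poincar\'e series}

In this section $V=\R^n$ carries a form $\la\,,\ra$ of signature $(p,k)$, with $p\geq k\geq2$ and $n=p+k$. We write $G=\OO(V)$ and $\HH=\HH^{p,k-1}=\{\la y,y\ra=-1\}$. A subspace is {\em null} if the form vanishes on it, and two null $k$-planes are {\em transverse} if their intersection is zero. The standard euclidean norm is $|\cdot|$.

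\subsection{Singular values and proper actions}\label{sec:sing}
In suitable orthonormal coordinates $y=(y_+,y_0,y_-)\in\R^k\oplus\R^{p-k}\oplus\R^k$ we have
$$\la y,y\ra=2\,y_+\cdot y_-+|y_0|^2.$$
By the Cartan decomposition, each $g\in G$ is a product $l\,a\,l'$, where $l,l'\in G$ are euclidean isometries and $a$ multiplies the $i$-th coordinate of $y_\pm$ by $e^{\pm\mu_i(g)}$ and fixes $y_0$. Here $\mu_1\geq\cdots\geq\mu_k\geq0$. Multiplying $g$ on either side by an element of a fixed compact set changes each $\mu_i(g)$ by a bounded amount. Also $\mu_i(g^{-1})=\mu_i(g)$.

Let $B_T=\{y\in\HH: |y|\leq T\}$.

\begin{lemma}\label{cartan}
If $gB_T$ meets $B_T$ then $e^{\mu_k(g)}\leq2T^2$. If $e^{\mu_k(g)}\leq T$ then $gB_T$ meets $B_T$.
\end{lemma}

\begin{proof}
We may assume $g=a$. If $y$ and $ay$ lie in $B_T$ then $1\leq2|y_+||y_-|\leq2e^{-\mu_k}T^2$. For the second claim take $y_0=0$ and $y_+=-y_-=(0,\ldots,0,1/\sqrt2)$.
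\end{proof}

Thus, for a properly discontinuous group $\Gamma$, each set $\{\gamma\in\Gamma:\mu_k(\gamma)\leq t\}$ is finite. We define $\omega$ and $\cP$ by Eqn.~\eqref{series}.

\subsection{A lower bound for the volume}
On the cone $\{ry: r>0,\ y\in\HH\}$, Lebesgue measure is $r^{n-1}dr\,d\vol$. Writing $y=(\sinh s\cdot u,\cosh s\cdot v)$ with $u\in S^{p-1}$ and $v\in S^{k-1}$, we see that $\vol(B_T)\geq cT^{n-2}$ for $T\geq2$, with $c>0$.

\begin{proposition}\label{count}
There is $c>0$ such that every quotient of $\HH$ satisfies
$$\vol(\Gamma\backslash\HH)\geq\frac{c\,T^{n-4}}{\cP(\log 2T^2)},\qquad T\geq2.$$
\end{proposition}

\begin{proof}
Let $f$ be the function on $\Gamma\backslash\HH$ which counts preimages in $B_T$. Then $\int f=\vol(B_T)$ and $\int f^2=\sum_\gamma\vol(B_T\cap\gamma B_T)$, so by Cauchy--Schwarz
$$\vol(B_T)^2\leq\vol(\Gamma\backslash\HH)\sum_{\gamma\in\Gamma}\vol(B_T\cap\gamma B_T).$$
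By Lemma~\ref{cartan}, only the elements with $\mu_k(\gamma)\leq\log2T^2$ contribute. Let $D_T\subset V$ be the euclidean ball of radius $T$. The cone $(0,1]\cdot(B_T\cap\gamma B_T)$ lies in $D_T\cap\gamma D_T$, and $k$ of the semi-axes of the ellipsoid $\gamma D_T$ are $Te^{-\mu_i(\gamma)}$. Hence
$$\vol(B_T\cap\gamma B_T)\leq n(2T)^ne^{-\omega(\gamma)}.\qedhere$$
\end{proof}

\subsection{Two easy cases}
Sometimes infinite volume can be seen without counting.

\begin{proposition}\label{easy}
A quotient $\Gamma\backslash\HH$ has infinite volume in each of the following cases.
\begin{enumerate}
\item $\Gamma$ preserves a non-degenerate subspace $U\neq0,V$.
\item $\Gamma$ preserves a null subspace $W\neq0$ and, up to scale, a non-degenerate symmetric bilinear form $\beta$ on $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Interchanging $U$ and $U^\perp$ if necessary, we may assume that $U$ contains a positive vector and $U^\perp$ a negative one. The points
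$$\sinh s\cdot u+\cosh s\cdot v,\qquad s>0,\quad u\in U,\quad v\in U^\perp,\quad \la u,u\ra=1=-\la v,v\ra,$$
form an open subset of $\HH$, on which $\Gamma$ acts only through $(u,v)$. The volume element is the product of an invariant measure in $(u,v)$ with $(\sinh s)^{\dim U-1}(\cosh s)^{\dim U^\perp-1}ds$. The latter has infinite integral.

(2) For $y\in V$ define $w_y\in W$ by $\beta(w_y,\cdot)=\la y,\cdot\ra|_W$. On the dense open cone $V^\circ$ where $\beta(w_y,w_y)\neq0$, put
$$s(y)=\frac{w_y}{\beta(w_y,w_y)}\in W.$$
Then $\la s(y),y\ra=1$. The map $s$ is unchanged by rescaling $\beta$, so it is $\Gamma$-equivariant, and it depends only on $y$ mod $W$. Therefore the shear $y\mapsto y+\frac38s(y)$ is an equivariant diffeomorphism of $V^\circ$ which preserves Lebesgue measure and adds $\frac34$ to $\la y,y\ra$. It follows that
$$y\mapsto2\left(y+\tfrac38s(y)\right)$$
is an equivariant diffeomorphism of $\HH\cap V^\circ$ which multiplies volume by $2^{n-2}$. So the non-empty open set $\Gamma\backslash(\HH\cap V^\circ)$ has infinite volume.
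\end{proof}

\section{Rays and their null planes}

From now on $p=k+1$, and $\Gamma\subset G$ acts properly discontinuously on $\HH$.

\subsection{Transversality from properness}
Fix two transverse null $k$-planes $V_+,V_-$. Then $V_0=(V_+\oplus V_-)^\perp$ is a positive line, and
\begin{equation}\label{split}
V=V_+\oplus V_0\oplus V_-.
\end{equation}

\begin{definition}
A {\em ray} is a sequence $g_i=hm_i$ in $G$, $i\geq0$, such that
\begin{enumerate}
\item each $m_i$ preserves the three summands of \eqref{split};
\item the steps $m_i^{-1}m_{i+1}$ are bounded;
\item $m_i^{-1}|_{V_+}\to0$;
\item $g_i\in\Gamma\cdot\mathcal C$ for some compact set $\mathcal C\subset G$ independent of $i$.
\end{enumerate}
The {\em plane} of the ray is $hV_+$.
\end{definition}

\begin{proposition}\label{rays}
If the planes of two rays $(g_i)$, $(g'_i)$ are not transverse, then there are indices $i'=i'(i)$ such that $g_i^{-1}g'_{i'}$ stays bounded as $i\to\infty$.
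\end{proposition}

\begin{proof}
We look for a point of $\HH$ which both $g_i^{-1}$ and $(g'_{i'})^{-1}$ send to a bounded region. The letter $C$ denotes constants which depend on the rays but not on the indices. Put $x=hV_+$, $x^*=hV_-$ and $N_i(v)=|g_i^{-1}v|$. These euclidean norms have the following properties.
\begin{itemize}
\item[(a)] $N_i\to0$ on $x$, and $N_i\leq C|\cdot|$ on $x^\perp=h(V_+\oplus V_0)$.
\item[(b)] A linear form on $x$ which is bounded by $N_i$ equals $\la r,\cdot\ra$ for some $r\in x^*$ with $N_i(r)\leq C$ and $|r|\leq C$.
\end{itemize}
Indeed, (a) follows from condition (3), since $m_i=\pm1$ on $V_0$. In (b), the first bound is obtained by applying $g_i^{-1}$, which carries $(x,x^*)$ to the fixed dual pair $(V_+,V_-)$. The second follows because $m_i|_{V_-}$ is the transpose of $m_i^{-1}|_{V_+}$, and so is bounded. We use primes for the corresponding objects of the second ray.

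Let $I=x\cap x'\neq0$, and let $\rho(i,i')$ be the maximum of $N'_{i'}/N_i$ on $I\setminus0$. For large $i$ we have $\rho(i,0)\geq1$, while $\rho(i,i')\to0$ as $i'\to\infty$. By condition (2), $\rho(i,i')\leq C\rho(i,i'+1)$. So we can choose $i'$ with
$$1\leq\rho:=\rho(i,i')\leq C.$$
Write $N=N_i$ and $N'=N'_{i'}$, and let $e\in I$ attain the maximum, with $N(e)=1$ and $N'(e)=\rho$. Then $e$ is a common principal axis of the two norms on $I$. That is, in terms of their scalar products,
$$\lambda:=(e,\cdot)_N=\rho^{-2}(e,\cdot)_{N'}\quad\text{on }I.$$
Thus $\lambda(e)=1$, and $\lambda$ is bounded on $I$ by both $N$ and $N'$.

Extend $\lambda$ to $x$ with the bound $N$, and to $x'$ with the bound $N'$. Property (b) gives vectors $r,r'$ representing these extensions, with $N(r)$, $N'(r')$, $|r|$, $|r'|$ all at most $C$. The difference $r-r'$ lies in $I^\perp=x^\perp+x'^\perp$. Since $x$ and $x'$ are fixed, we can write $r-r'=s'-s$, with $s\in x^\perp$, $s'\in x'^\perp$ and $|s|,|s'|\leq C$. By (a), the vector
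$$v:=r+s=r'+s'$$
has $|v|,N(v),N'(v)\leq C$. Moreover $\la v,e\ra=1$ and $\la e,e\ra=0$. Hence
$$y:=v-\tfrac12\bigl(1+\la v,v\ra\bigr)e$$
lies in $\HH$ and has $N(y),N'(y)\leq C$.

Finally, write $g_i=\gamma c$ and $g'_{i'}=\gamma'c'$ as in condition (4). The element $\gamma^{-1}\gamma'$ maps the point $\gamma'^{-1}y$ to $\gamma^{-1}y$, and both lie in a fixed compact subset of $\HH$. By properness, $\gamma^{-1}\gamma'$ takes finitely many values.
\end{proof}

\subsection{Hyperbolic elements}
Call $c\in G$ {\em hyperbolic} if it has $k$ eigenvalues of modulus $>1$, counted with multiplicity. Grouping its generalized eigenspaces by modulus ($>1$, $=1$, $<1$) gives a decomposition $V_+(c)\oplus V_0(c)\oplus V_-(c)$ of the form \eqref{split}.

\begin{cor}\label{hyp}
Let $c,\gamma\in\Gamma$, with $c$ hyperbolic. If $\gamma V_+(c)\cap V_+(c)\neq0$ then $\gamma$ preserves the line $V_0(c)$.
\end{cor}

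\begin{proof}
Apply Prop.~\ref{rays} to the rays $c^i$ and $\gamma c^i$. The elements $c^{-i}\gamma c^{i'}$ of the discrete group $\Gamma$ are bounded, so two of them, with different $i$, coincide. Hence $\gamma c^b\gamma^{-1}=c^a$ for some non-zero integers $a,b$. Now use $V_0(c^a)=V_0(c^b)=V_0(c)$.
\end{proof}

\subsection{Parity}
The next fact is the only place where the proof of Thm.~\ref{linear} uses that $k$ is odd.

\begin{lemma}\label{odd}
If $k$ is odd, no positive vector is orthogonal to three pairwise transverse null $k$-planes.
\end{lemma}

\begin{proof}
The orthogonal complement of the vector would be the direct sum of the first two planes, and the third plane would be the graph of an isomorphism between them. The graph is null, so in dual bases this isomorphism is a skew-symmetric $k\times k$ matrix. Such a matrix is singular.
\end{proof}

\section{Completely reducible groups: packing ellipsoids}

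Here we prove Thm.~\ref{linear}. We take the elements of $\Gamma$ with $j\leq\mu_k<j+1$, modify them slightly, and use them as the letters of an alphabet (Sect.~\ref{sec:alphabet}). Infinite words give rays, and after thinning the alphabet, different first letters give transverse planes (Sect.~\ref{sec:chains}). The packing argument is in Sect.~\ref{sec:pack}. The point requiring care is that we have no upper bound for $\mu_1$ on the letters, and the final estimate must not depend on one.

\subsection{The Zariski closure}
Passing to a subgroup of finite index, or conjugating in $G$, does not affect the conclusion of Thm.~\ref{linear}. The Zariski closure of $\Gamma$ is reductive. So we may assume that $\Gamma$ is Zariski dense in a group $L\subset G$, the identity component of a real reductive algebraic group, and that $L$ is stable under transposition \cite{Mo}.

We use the standard structure theory \cite[Ch.~VII]{Kn}. Let $K$ be the group of orthogonal matrices in $L$, let $\fa$ be a maximal abelian space of symmetric matrices in its Lie algebra, and let $\fa^+$ be a closed Weyl chamber. Each $g\in L$ lies in $Ke^{\kappa(g)}K$ for a unique $\kappa(g)\in\fa^+$. The centralizer of $\fa$ is $Z=M\times\exp\fa$, with $M\subset K$; let $\ell:Z\to\fa$ be the resulting homomorphism. Let $N^\pm$ be the unipotent subgroups given by the positive and negative roots. Multiplication is a diffeomorphism from $N^-\times Z\times N^+$ onto a Zariski open subset of $L$, the {\em big cell}.

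An element of $L$ is {\em loxodromic} if it is conjugate to some $b\in Z$ with $\alpha(\ell(b))>0$ for all positive roots $\alpha$.

\begin{theorem}[Benoist--Labourie \cite{BL}, Prasad \cite{Pr}]\label{lox}
In a Zariski dense subgroup of a connected semisimple real algebraic group, the loxodromic elements form a Zariski dense subset.
\end{theorem}

Applying this to the adjoint group of $L$ and conjugating $\Gamma$ in $L$, we may assume that $\Gamma$ contains an element $b\in Z$ as above.

Let $\|\cdot\|$ be the Hilbert--Schmidt norm on matrices. For $u\in N^-$, the matrix $u-1$ is a sum of weight vectors of $\operatorname{ad}\fa$ whose weights are non-empty sums of negative roots. Distinct weight spaces are orthogonal, and the same remarks apply to $N^+$. So if $z\in Z$ has $\alpha(\ell(z))\geq s\geq0$ for all positive roots, then
\begin{equation}\label{contract}
\|zuz^{-1}-1\|\leq e^{-s}\|u-1\|,\qquad\|z^{-1}\nu z-1\|\leq e^{-s}\|\nu-1\|
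\end{equation}
for all $u\in N^-$ and $\nu\in N^+$. We let $\Omega=\{u\in N^-:\|u-1\|\leq1\}$, a compact set.

\subsection{The alphabet}\label{sec:alphabet}
Decompose $V$ into the weight spaces $V_\chi$ of $\fa$. The form $\la\,,\ra$ pairs $V_\chi$ with $V_{-\chi}$, and the singular values of $g\in L$ are the numbers $e^{\chi(\kappa(g))}$. Suppose $\mu_k(g)>0$. Then the zero weight space is a line and no other weight vanishes on $\kappa(g)$. We assign to $g$ a {\em type} $(\sigma,\chi_0)$, where $\sigma$ is the set of weights which are positive on $\kappa(g)$ and $\chi_0\in\sigma$ is chosen so that
$$\chi_0(\kappa(g))=\mu_k(g).$$

There are finitely many types. Fix one that occurs, and for an integer $j\geq1$ consider the finite set
$$S=\{\gamma\in\Gamma\text{ of type }(\sigma,\chi_0):\ j\leq\mu_k(\gamma)<j+1\}.$$
A constant is called {\em uniform} if it does not depend on $j$. The bound on $\cP$ in Thm.~\ref{linear} follows by summing over $j$ and over the types in

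\begin{proposition}\label{slice}
For all large $j$, the sum $\sum_{\gamma\in S}e^{-\omega(\gamma)}$ is at most a uniform constant.
\end{proposition}

The proof is completed in Sect.~\ref{sec:pack}. Put $V_\pm=\bigoplus_{\chi\in\sigma}V_{\pm\chi}$. Together with the zero weight space $V_0=\R e_0$, these give a decomposition \eqref{split}, preserved by $Z$. Positive roots are non-negative on $\fa^+$, so $N^+$ preserves $V_+$ and $N^-$ preserves $V_-$. The unipotent group $N^-$ then preserves $V_-^\perp=V_0\oplus V_-$ and the affine space $e_0+V_-$.

\begin{lemma}\label{alphabet}
There are a finite set $F\subset\Gamma$ and a constant $C_0$, both uniform, with the following property for all large $j$. For each $\gamma\in S$ there is $a_\gamma\in F\gamma F$ such that for every $u\in\Omega$
$$a_\gamma u=u'z\nu,\qquad u'\in\Omega,\quad z\in Z,\quad\nu\in N^+,$$
where $\|\nu-1\|\leq1$, $|\ell(z)-\kappa(\gamma)|\leq C_0$, and all positive roots and all weights in $\sigma$ are at least $1$ on $\ell(z)$.
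\end{lemma}

\begin{proof}
By Zariski density, any element of $L$ can be moved into the big cell by multiplying it by an element of $\Gamma$, on whichever side we choose. For elements in a given compact set, finitely many multipliers suffice to bring them into a compact subset of the cell.

Write $\gamma=le^\kappa l'$, with $l,l'\in K$ and $\kappa=\kappa(\gamma)$. Choose $f'$ in a fixed finite set so that $l'f'=u_2z_2\nu_2$, with bounded factors in $N^-,Z,N^+$. Then $\gamma f'=c\,e^\kappa z_2\nu_2$, where $c=le^\kappa u_2e^{-\kappa}$ is bounded, by \eqref{contract}. Next choose $f$ in a fixed finite set so that $fc=u_1z_1\nu_1$, again with bounded factors. We get
$$f\gamma f'=u_1\,(z_1e^\kappa z_2)\,\nu_3,\qquad\nu_3=(e^\kappa z_2)^{-1}\nu_1(e^\kappa z_2)\,\nu_2,$$
and $\nu_3$ is bounded, by \eqref{contract}. Put
$$a_\gamma=b^rf\gamma f'b^r=u_4z_4\nu_4,$$
where $u_4=b^ru_1b^{-r}$, $z_4=b^rz_1e^\kappa z_2b^r$ and $\nu_4=b^{-r}\nu_3b^r$. As $r\to\infty$, we have $u_4,\nu_4\to1$ and $\alpha(\ell(z_4))\to\infty$ for all positive roots, uniformly in $\gamma$ and $j$.

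The compact set $\Omega$ lies in the big cell. So for large $r$ and all $u\in\Omega$ we can write $\nu_4u=u_5z_5\nu$, with $\|u_5-1\|\leq2$, $|\ell(z_5)|\leq1$ and $\|\nu-1\|\leq1$. Then
$$a_\gamma u=(u_4\,z_4u_5z_4^{-1})\,(z_4z_5)\,\nu.$$
Fix $r$ so large that the first factor lies in $\Omega$ and all positive roots are at least $1$ on $\ell(z_4z_5)$. This determines $F$ and $C_0$. Finally, for $\chi\in\sigma$ we have $\chi(\ell(z_4z_5))\geq j-C_0|\chi|$, which is at least $1$ for large $j$.
\end{proof}

\subsection{Chains}\label{sec:chains}

\begin{definition}
A {\em chain} consists of {\em letters} $\gamma_1,\gamma_2,\ldots\in S$ and elements $u_0,u_1,\ldots\in\Omega$ such that
$$a_{\gamma_i}u_i=u_{i-1}z_i\nu_i,\qquad z_i\in Z,\quad\nu_i\in N^+,\quad i\geq1.$$
Its {\em plane} is $u_0V_+$ and its {\em point} is $u_0e_0\in e_0+V_-$.
\end{definition}

The factorization is unique, so $z_i$ and $\nu_i$ satisfy the bounds of Lemma~\ref{alphabet}, and $u_{i-1}$ is a continuous function of $\gamma_i$ and $u_i$. Since $S$ is finite and $\Omega$ is compact, the chains form a compact space in the product topology, and every sequence of letters occurs in some chain. Deleting the first $i$ letters, and $u_0,\ldots,u_{i-1}$, gives a chain again, the {\em $i$-th shift}.

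Put $w_i=a_{\gamma_1}\cdots a_{\gamma_i}\in\Gamma$ and $m_i=z_1\cdots z_i\in Z$, with $w_0=m_0=1$.

\begin{lemma}\label{normal}
For every chain and every $i\geq0$,
\begin{equation}\label{umc}
w_i=u_0\,m_i\,c_i,
\end{equation}
where $c_i$ lies in a uniform compact subset of $G$ and $c_i^{-1}V_+$ is the plane of the $i$-th shift. In particular, $(u_0m_i)$ is a ray.
\end{lemma}

\begin{proof}
We have
$$w_iu_i=u_0z_1\nu_1\cdots z_i\nu_i=u_0m_i\nu,\qquad\nu=\prod_{s=1}^i(z_{s+1}\cdots z_i)^{-1}\nu_s(z_{s+1}\cdots z_i).$$
By \eqref{contract}, the $s$-th factor of $\nu$ is within $e^{s-i}$ of the identity. So $\nu\in N^+$ is uniformly bounded, and $c_i=\nu u_i^{-1}$ satisfies $c_i^{-1}V_+=u_iV_+$. The steps $z_i$ are bounded because $S$ is finite, and $m_i^{-1}$ has operator norm at most $e^{-i}$ on $V_+$.
\end{proof}

The bound on the steps is not uniform, and so neither is the bound given by Prop.~\ref{rays}. We get around this by extracting from that proposition an exact equality.

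\begin{proposition}\label{first}
There is a uniform constant $t_1$ such that, if two chains with first letters $\gamma,\gamma'$ have non-transverse planes, then $\mu_k(a_\gamma^{-1}a_{\gamma'})\leq t_1$.
\end{proposition}

\begin{proof}
Let $u=u_0^{-1}u_0'\in N^-$. By Prop.~\ref{rays}, the elements
$$m_i^{-1}u\,m'_{i'}=(m_i^{-1}um_i)(m_i^{-1}m'_{i'})$$
of the closed subgroup $N^-\rtimes Z$ are bounded. So $m_i^{-1}um_i$ is bounded. By \eqref{contract}, $\|u-1\|\leq e^{-i}\|m_i^{-1}um_i-1\|\to0$. Hence $u_0=u_0'$.

Now Eqn.~\eqref{umc}, with $i=1$, gives $a_\gamma^{-1}a_{\gamma'}=c_1^{-1}zc_1'$, where $z=z_1^{-1}z_1'$. Since $\chi_0$ is a non-zero weight, $|\chi_0(\ell(z))|$ is one of the numbers $\mu_1(z),\ldots,\mu_k(z)$. Both $\chi_0(\kappa(\gamma))$ and $\chi_0(\kappa(\gamma'))$ lie in $[j,j+1)$, so
$$\mu_k(z)\leq|\chi_0(\ell(z))|\leq1+2C_0|\chi_0|.$$
The factors $c_1,c_1'$ change $\mu_k$ by at most a uniform constant.
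\end{proof}

Join two distinct elements $\gamma,\gamma'\in S$ by an edge if $\mu_k(a_\gamma^{-1}a_{\gamma'})\leq t_1$. Only finitely many elements of $\Gamma$ have $\mu_k\leq t_1$, and $\gamma\mapsto a_\gamma$ is at most $|F|^2$-to-one. So the degree of this graph is uniformly bounded, and $S$ can be colored with a uniform number of colors so that neighbors have different colors.

It is therefore enough to prove Prop.~\ref{slice} for one color class $S'$. From now on all letters are taken from $S'$, so that {\em chains with different first letters have transverse planes}.

\subsection{Proofs of Proposition \ref{slice} and Theorem \ref{linear}}\label{sec:pack}

\begin{lemma}\label{separate}
There is $\epsilon>0$, possibly depending on $j$, with the following property. If two chains, with points $y,y'$, have the same first $i\geq0$ letters and different $(i+1)$-st letters, then
$$|w_i^{-1}(y-y')|\geq\epsilon.$$
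\end{lemma}

\begin{proof}
We have $w_i=u_0m_ic_i=u_0'm_i'c_i'$. Since $N^-Z$ preserves $V_-$ and $Ze_0\subset\{\pm e_0\}$,
$$w_i^{-1}y=\pm c_i^{-1}e_0,\qquad w_i^{-1}y'=\pm c_i'^{-1}e_0,\qquad c_i^{-1}V_-=w_i^{-1}V_-=c_i'^{-1}V_-.$$
Suppose there is no such $\epsilon$. Take a sequence of pairs of chains for which $|w_i^{-1}(y-y')|\to0$, and pass to a subsequence along which $c_i$, $c_i'$ and the two $i$-th shifts converge. The limits $c,c'$ satisfy
$$c^{-1}e_0=\pm c'^{-1}e_0,\qquad c^{-1}V_-=c'^{-1}V_-.$$
The planes $c^{-1}V_+$ and $c'^{-1}V_+$ belong to chains with different first letters, so they are transverse. Each is transverse to $c^{-1}V_-$, and all three are orthogonal to the positive vector $c^{-1}e_0$. This contradicts Lemma~\ref{odd}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{slice}]
Each $z_i^{-1}$ expands $V_-$, and $u_0$ preserves $V_-$. So Eqn.~\eqref{umc} gives a constant $C_1$ such that, along any chain,
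\begin{equation}\label{monotone}
|w_i^{-1}v|\leq C_1|w_r^{-1}v|,\qquad v\in V_-,\quad0\leq i\leq r.
\end{equation}
Fix $r$. For each word $(\gamma_1,\ldots,\gamma_r)$ in $S'$, choose a chain which begins with it, let $y$ be its point, and form the ellipsoid
$$E=y+\{v\in V_-:|w_r^{-1}v|<\epsilon/2C_1\}\subset e_0+V_-.$$

These ellipsoids are pairwise disjoint. Indeed, suppose that two of them meet, and that their words first differ at the $(i+1)$-st letter. Then \eqref{monotone} gives $|w_i^{-1}(y-y')|<\epsilon$, contrary to Lemma~\ref{separate}. By \eqref{monotone} with $i=0$, they all lie within distance $\epsilon$ of the compact set $\Omega e_0$. So their total $k$-dimensional volume is bounded independently of $r$.

On the other hand, $E-y$ contains the image under $u_0m_r$ of a ball in $V_-$ whose radius depends neither on $r$ nor on the word. The determinant of $u_0$ on $V_-$ is $1$. By Lemma~\ref{alphabet},
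$$\bigl|\det(z_i|_{V_-})\bigr|=\exp\Bigl(-\sum_{\chi\in\sigma}\dim V_\chi\cdot\chi(\ell(z_i))\Bigr)\geq C_2^{-1}e^{-\omega(\gamma_i)},$$
with $C_2$ {\em uniform}. Summing over all words, we find that
$$\Bigl(C_2^{-1}\sum_{\gamma\in S'}e^{-\omega(\gamma)}\Bigr)^r$$
stays bounded as $r\to\infty$. Hence $\sum_{\gamma\in S'}e^{-\omega(\gamma)}\leq C_2$.
\end{proof}

This proves $\cP(t)\leq C(1+t)$. Since $n=2k+1$, Prop.~\ref{count} now shows that the volume of a quotient is at least a positive multiple of $T^{2k-3}/\log T$, for all $T\geq2$. So it is infinite, and Thm.~\ref{linear} is proved.

\begin{rmrk}
For even $k$, Lemma~\ref{odd} is false and we obtain no bound. In particular, we do not decide whether the 4-dimensional anti-de Sitter space $\HH^{3,1}$ has a quotient of finite volume.
\end{rmrk}

\section{Groups with an invariant null subspace}\label{sec:null}

We now prove Thm.~\ref{main}. Let $k=3$, and suppose that $\Gamma\backslash\HH^{4,2}$ is a quotient of finite volume. Passing to a subgroup of finite index, we assume that the Zariski closure of $\Gamma$ is Zariski connected.

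\subsection{Reduction to two cases}
By Thm.~\ref{linear}, $\Gamma$ is not completely reducible. So some invariant subspace $U$ is degenerate, and $U\cap U^\perp$ is a non-zero invariant null subspace. Let $W$ be a minimal such subspace. Then $\Gamma$ acts irreducibly on $W$, and $\dim W\leq3$.

By Prop.~\ref{easy}(2), $\Gamma$ does not preserve a non-degenerate symmetric form on $W$ up to scale. In particular $\dim W\neq1$. A connected irreducible algebraic subgroup of $\GL_2(\R)$ consists of similarities or contains $\SL_2(\R)$. A connected irreducible algebraic subgroup of $\GL_3(\R)$ is conjugate, up to scalars, to $\SO(3)$, $\SO(2,1)$ or $\SL_3(\R)$. We conclude that $\dim W$ is $2$ or $3$, and that {\em the Zariski closure of $\Gamma|_W$ contains $\SL(W)$}. The commutator subgroup $[\Gamma,\Gamma]$, and each later term of the derived series, then has Zariski dense image in $\SL(W)$.

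\subsection{An invariant null 3-plane}
Suppose $\dim W=3$. By Thm.~\ref{lox}, some $c\in[\Gamma,\Gamma]$ has three real eigenvalues on $W$, none equal to $\pm1$. Their inverses are the eigenvalues on $V/W^\perp\simeq W^*$, so $c$ is hyperbolic. Replacing $c$ by its inverse if necessary, we have $\dim(V_+(c)\cap W)\geq2$. Since $W$ is invariant and 3-dimensional, $\gamma V_+(c)\cap V_+(c)\neq0$ for every $\gamma\in\Gamma$. By Cor.~\ref{hyp}, $\Gamma$ preserves the positive line $V_0(c)$. This contradicts Prop.~\ref{easy}(1).

\subsection{An invariant null 2-plane}
Suppose $\dim W=2$. Then $V'=W^\perp/W$ has signature $(2,1)$. Let $\HH^2\subset V'$ be one sheet of its hyperboloid of unit negative vectors. After passing again to a subgroup of finite index, we have representations
$$\rho_1:\Gamma\to\GL(W),\qquad\rho_2:\Gamma\to\SO_0(V').$$
Over each point of $\HH^2$ lies an affine plane in $\HH^{4,2}\cap W^\perp$, parallel to $W$. An affine map has a fixed point unless its linear part has eigenvalue $1$. Since $\Gamma$ acts freely, we get
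\begin{equation}\label{star}
\rho_2(\gamma)\text{ fixes a point of }\HH^2\ \Longrightarrow\ \det(\rho_1(\gamma)-1)=0.
\end{equation}

\begin{proposition}\label{fuchs}
The representation $\rho_2$ is faithful, with discrete image.
\end{proposition}

\begin{proof}
We use twice the fact that a subgroup of $\GL(W)$ normalized by $\SL(W)$ either contains $\SL(W)$ or consists of scalars.

\smallskip\noindent(a) {\em The image of $\rho_2$ is Zariski dense.} Otherwise it is solvable, and some term of the derived series of $\Gamma$ lies in $\ker\rho_2$. The Zariski closure of its image under $\rho_1$ contains $\SL(W)$, which contradicts \eqref{star}.

\smallskip\noindent(b) {\em The kernel $\Delta$ of $\rho_2$ is trivial.} The Zariski closure of $\rho_1(\Delta)$ is normalized by $\SL(W)$, so it is trivial, by \eqref{star}. Thus $\Delta$ fixes $W$ pointwise.

The Zariski closure of $(\rho_1,\rho_2)([\Gamma,\Gamma])$ projects densely to both $\SL(W)$ and $\SO(V')$, so it is semisimple. By Thm.~\ref{lox} there is $c\in[\Gamma,\Gamma]$ which is loxodromic in both factors. Then $c$ is hyperbolic and has no eigenvalue of modulus $1$ on $W$. So $V_0(c)\subset W^\perp$ and, after inverting $c$ if necessary, $V_+(c)\cap W\neq0$.

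Every element of $\Delta$ fixes this intersection pointwise, and therefore preserves $V_0(c)$, by Cor.~\ref{hyp}. As the positive line $V_0(c)$ injects into $V'$, the group $\Delta$ fixes it pointwise. The space of $\Delta$-fixed vectors in $W^\perp$ is thus strictly larger than $W$. It is $\Gamma$-invariant, so by (a) it is all of $W^\perp$. Since $W^\perp$ meets $\HH^{4,2}$ and the action is free, $\Delta$ is trivial.

\smallskip\noindent(c) {\em The image of $\rho_2$ is discrete.} If not, it is dense in $\SO_0(V')$, by (a). For a neighborhood $O$ of the identity in $\SO_0(V')$, let $Y_O\subset\GL(W)$ be the Zariski closure of $\rho_1(\rho_2^{-1}(O))$. By the descending chain condition, $Y_O$ is the same set $Y$ for all sufficiently small $O$. By continuity of multiplication, inversion and conjugation, $Y$ is a group normalized by $\rho_1(\Gamma)$, and hence by $\SL(W)$.

Choose $\gamma_0$ such that $\rho_2(\gamma_0)$ is a non-trivial rotation. Non-trivial rotations form an open set, so by \eqref{star} every element of $\rho_1(\gamma_0)Y$ has eigenvalue $1$. Hence $Y$ does not contain $\SL(W)$, and it consists of scalars. The subgroup $\rho_1^{-1}(Y)$ contains $\rho_2^{-1}(O)$ for small $O$, so it has dense image under $\rho_2$. The same is then true of its commutator subgroup, which lies in $\ker\rho_1$. Thus any $\gamma\in\Gamma$ can be multiplied by an element of $\ker\rho_1$ so that its image under $\rho_2$ becomes a rotation. By \eqref{star}, every $\rho_1(\gamma)$ has eigenvalue $1$, which is absurd.
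\end{proof}

Let $s_1(\gamma)\geq s_2(\gamma)$ be the singular values of $\rho_1(\gamma)$. Those of $\rho_2(\gamma)$, for the induced euclidean norm on $V'$, are $1$ and $e^{\pm d(\gamma)}$, where $d(\gamma)$ is the distance by which $\rho_2(\gamma)$ moves a base point $o\in\HH^2$. Now $e^{\omega(\gamma)}$ is the operator norm of $\gamma$ on $\Lambda^3V$. This is at least its norm on the subquotient $W\otimes V'\otimes(V/W^\perp)$, so
\begin{equation}\label{levi}
e^{-\omega(\gamma)}\leq e^{-d(\gamma)}\,\frac{s_2(\gamma)}{s_1(\gamma)}.
\end{equation}
The series $\sum e^{-d(\gamma)}$ of a Fuchsian group may diverge. We show next that the extra factor makes it converge.

\subsection{A twisted Poincar\'e series}

\begin{lemma}\label{twisted}
$\displaystyle\sum_{\gamma\in\Gamma}e^{-d(\gamma)}\bigl(s_2(\gamma)/s_1(\gamma)\bigr)^{1/2}<\infty$.
\end{lemma}

\begin{proof}
Give $\mathbb P(W)=\RP^1$ its rotation-invariant probability measure. Let $\pi$ be the orthogonal representation of $\Gamma$ on half-densities, $\mathcal H=L^2(\RP^1)$, given by $\rho_1$. The derivative of $\rho_1(\gamma)$ on $\RP^1$ has absolute value at least $s_2/s_1$, so the constant function $\mathbf 1$ satisfies
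\begin{equation}\label{coef}
(\pi(\gamma)\mathbf 1,\mathbf 1)\geq\bigl(s_2(\gamma)/s_1(\gamma)\bigr)^{1/2}.
\end{equation}

The stabilizer in $\mathrm{PGL}_2(\R)$ of a probability measure on $\RP^1$ is compact or preserves a set of one or two points \cite{Fu}. So $\rho_1(\Gamma)$ preserves no such measure. It follows that $\pi$ has no almost invariant unit vectors, since their squares would accumulate on an invariant measure. That is, for some finite set $A\subset\Gamma$,
\begin{equation}\label{gap}
\|\psi\|^2\leq C\sum_{\gamma\in A}\|\pi(\gamma)\psi-\psi\|^2,\qquad\psi\in\mathcal H.
\end{equation}

Let $\Sigma=\rho_2(\Gamma)\backslash\HH^2$, a complete hyperbolic orbifold. Let $D$ be the unit disc about $o$, and $D'$ a disc containing $D$ and its translates by $A$. Consider a smooth equivariant map $h:\HH^2\to\mathcal H$, with mean $\bar h$ on $D'$. The Poincar\'e inequality bounds $\int_{D'}\|h-\bar h\|^2$ by a multiple of $\int_{D'}\|dh\|^2$. By equivariance, a bound of the same form holds for $\|\pi(\gamma)\bar h-\bar h\|^2$, $\gamma\in A$, and so, by \eqref{gap}, for $\|\bar h\|^2$. As $D'\to\Sigma$ has bounded multiplicity, we obtain
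\begin{equation}\label{poincare}
\int_D\|h\|^2\leq C\int_\Sigma\|dh\|^2.
\end{equation}

Take a non-zero smooth function $\varphi\geq0$ supported in $D$, and put
$$f(x)=\sum_\gamma\varphi(\gamma^{-1}x)\,\pi(\gamma)\mathbf 1,$$
where $\Gamma$ acts on $\HH^2$ through $\rho_2$. This map is equivariant, with compact support in $\Sigma$. For $\lambda>0$ let $h=(d^*d+\lambda)^{-1}f$. Then
$$\int_\Sigma\|dh\|^2\leq\int_\Sigma(h,f)=\int_D\varphi\,(h,\mathbf 1)\leq C\Bigl(\int_\Sigma\|dh\|^2\Bigr)^{1/2},$$
the last step by \eqref{poincare}. So $\int_\Sigma(h,f)$ is bounded independently of $\lambda$. The resolvent is given by the positive, integrable Green kernel $G_\lambda$ of $\HH^2$, so that
$$\int_\Sigma(h,f)=\sum_\gamma(\pi(\gamma)\mathbf 1,\mathbf 1)\iint\varphi(x)\,G_\lambda(x,\gamma x')\,\varphi(x')\,dx\,dx'.$$
As $\lambda$ decreases to $0$, the value of $G_\lambda$ at distance $r$ increases to $\frac1{2\pi}\log\coth\frac r2\geq\frac1\pi e^{-r}$. The lemma follows from \eqref{coef} and monotone convergence.
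\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{six}}\label{sec:cor}

\begin{proof}[End of the proof of Thm.~\ref{main}]
Only the case $\dim W=2$ remains. By Eqn.~\eqref{levi} and Lemma~\ref{twisted}, the function $\cP$ is bounded. By Prop.~\ref{count}, the volume of the quotient is at least a positive multiple of $T^3$ for all $T\geq2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{six}]
We may assume that the manifold is connected and, after multiplying the metric by a non-zero constant, that its curvature is $-1$. If its signature $(p,q)$ has $p,q\geq2$, it is a quotient $\Gamma\backslash\HH^{p,q}$. For $p\leq q$ the group $\Gamma$ is finite \cite{Wo1}, so the volume is infinite. This leaves $(3,2)$ and $(4,2)$, and the latter is Thm.~\ref{main}.

Benoist \cite{Be} proved that a group acting properly discontinuously on $\HH^{3,2}$ is virtually abelian (this also follows from \cite[Thm.~1.1]{Ka}). So we may assume that $\Gamma$ is abelian. A minimal invariant subspace $U\subset\R^6$ then has dimension at most $2$, and $\Gamma$ acts on it by similarities of some euclidean structure. By minimality, $U$ is either non-degenerate or null. In both cases the volume is infinite, by Prop.~\ref{easy}.
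\end{proof}

\end{document}
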